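\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\hs{\mathfrak h}
\newcommand\ks{\mathfrak k}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\Min{\mathrm{Min}}
\newcommand\supp{\mathrm{supp}}

\title{Bicombings and solvable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a semihyperbolic group acts properly on a locally finite
CAT(0) cube complex, of any dimension, then its finitely generated
torsion-free solvable subgroups are virtually abelian. The same holds for
groups with a synchronous bicombing by paths of unrestricted length, or with
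an asynchronous bicombing by quasigeodesics. The obstruction used in the
proof also shows that a group of piecewise linear homeomorphisms of the
interval with such a bicombing is abelian, and that every equivariant
bicombing of Thompson's group $F$ has width at least $cN^{1/3}$ on the ball
of radius $N$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We have two aims in this paper: to prove a solvable subgroup theorem for
bicombable groups which does not depend on any bound on dimension, and to
measure how far Thompson's group $F$ is from having a bounded bicombing.

The Solvable Subgroup Theorem states that a solvable subgroup of a group
acting properly and cocompactly on a CAT(0) space is virtually abelian
\cite[II.7.8]{BH}. Gersten and Short \cite{GS} obtained this conclusion for
polycyclic subgroups of biautomatic groups. Alonso and Bridson \cite{AB}
extended their result to semihyperbolic groups, a class containing both
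CAT(0) groups and biautomatic groups. To our knowledge it has remained open
since then whether ``polycyclic'' can be replaced by ``finitely generated
solvable''. The difficulty is that a semihyperbolic group is not known to be
finite dimensional, and its abelian subgroups are not known to be finitely
generated (see \cite[III.$\Gamma$.4]{BH}). In particular, the wreath product
$\Z\wr\Z$ has not been ruled out as a subgroup.

The natural place to look for a counterexample is among groups acting on
infinite dimensional cube complexes. Farley \cite{Fa1,Fa2} constructed proper
actions on locally finite CAT(0) cube complexes for diagram groups over finite
presentations and for Thompson's groups $F$, $T$ and $V$. Finitely generated
abelian subgroups are well behaved under such actions, by work of Haglund
\cite{Ha}, Cornulier \cite{Co}, Woodhouse \cite{Wo} and Genevois \cite{Ge}.
Solvable subgroups are not, since $F$ contains $\Z\wr\Z$. At the same time
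$F$ is of type $F_\infty$, and Guba \cite{Gu} showed that its Dehn function is
quadratic. Thus neither the action nor the usual consequences of
semihyperbolicity exclude this subgroup.

We show that the action and the bicombing together do exclude it.
Theorem~\ref{thm:solvable} states that if a group with a bounded bicombing
acts properly on a locally finite CAT(0) cube complex, then all of its
finitely generated torsion-free solvable subgroups are virtually abelian. The
action need not be cocompact, the orbit map need not be a quasi-isometric
embedding, and nothing is assumed about centralizers. The bicombing may be
either synchronous with paths of arbitrary length, or asynchronous with
quasigeodesic paths. This answers the solvable subgroup question for
torsion-free subgroups of these groups. We do not settle it for arbitrary
semihyperbolic groups, nor for subgroups with torsion such as $(\Z/2)\wr\Z$.

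The proof compares two ways of lighting a row of $n$ lamps in
$\Z\wr\Z=\langle a,t\rangle$, each to brightness $L$. The element $(a^Lt)^n$
lights them from left to right, and $(a^Lt^{-1})^n$ lights them from right to
left. For large $n$ the combing path of each element is forced to follow the
corresponding order, so that halfway along the two paths are a distance of
order $nL$ apart. However, after a translation their endpoints are at a
distance of order $n$, independent of $L$.

The same argument applies to groups of piecewise smooth homeomorphisms of the
circle, with no cube complex present (Theorem~\ref{thm:pl}), and it can be
made quantitative. It was recently shown that $F$ is not automatic \cite{NA},
but that result does not restrict combings which are not given by a regular
language, and Sapir \cite[Problem~4.3]{Sap} had asked about semihyperbolicity.
Theorem~\ref{thm:solvable} rules out a bounded bicombing of $F$.
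Theorem~\ref{thm:width} goes further, and shows that the width of every
equivariant bicombing of $F$ grows at least as fast as a cube root.

In Section~\ref{sec:bicombings} we define the bicombings under consideration
and locate the combing paths of powers. In Section~\ref{sec:lamps} we
introduce lamp functions and show that they obstruct these bicombings. We
construct lamp functions from actions on cube complexes in
Section~\ref{sec:cubes}, and deduce the solvable subgroup theorem in
Section~\ref{sec:solvable}. Section~\ref{sec:pl} treats piecewise smooth
homeomorphisms, and Section~\ref{sec:width} contains the width estimate
for $F$.

\section{Bicombings of groups}\label{sec:bicombings}

\subsection{Synchronous and asynchronous bicombings}

Let $G$ be a group with a finite symmetric generating set $S$, word length
$|\cdot|$, and word metric $d(g,h)=|g^{-1}h|$. All actions are on the left.

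A {\em bicombing} of $G$ assigns to each $g\in G$ a number $\ell_g\in\N$ and a
map $\sigma_g:\N\to G$ with $\sigma_g(0)=1$, with $\sigma_g(i)=g$ for
$i\ge\ell_g$, and with $d(\sigma_g(i),\sigma_g(i+1))\le1$ for all $i$. The
path from $h$ to $hg$ is understood to be the translate $h\sigma_g$, so our
bicombings are always equivariant. The {\em width} of the bicombing is the
nondecreasing function
$$
w(N):=\max\{\,d(x\sigma_g(i),\sigma_{xgy}(i)) \mid
|g|\le N,\ x,y\in S\cup\{1\},\ i\in\N\,\}.
$$

\begin{definition}\label{def:admissible}
A bicombing is {\em admissible} if there is a constant $K\ge1$ for which at
least one of the following holds.
\begin{enumerate}
\item (Synchronous case.) For all $N$ we have $w(N)\le K$.
\item (Asynchronous quasigeodesic case.) For all $g\in G$ and
$x,y\in S\cup\{1\}$, the images of $x\sigma_g$ and $\sigma_{xgy}$ are at
Hausdorff distance at most $K$, and
$d(\sigma_g(i),\sigma_g(j))\ge |i-j|/K-K$ whenever $0\le i,j\le\ell_g$.
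\end{enumerate}
\end{definition}

We say that $G$ has an admissible bicombing if it has one for some finite
generating set. Groups satisfying (1) are the bicombable groups of Short
\cite{Sh}. Semihyperbolic groups are those with a bicombing satisfying both
(1) and (2); see \cite[III.$\Gamma$.4]{BH}.

Multiplying by one generator at a time shows that every bicombing satisfies
\begin{equation}\label{eq:width}
d(u\sigma_g(i),\sigma_{ugv}(i))\le(|u|+|v|)\,w(|u|+|g|+|v|)
\end{equation}
for all $u,g,v\in G$ and $i\in\N$. In the same way, writing $d_H$ for the
Hausdorff distance between images, every admissible bicombing satisfies
\begin{equation}\label{eq:hausdorff}
d_H(u\sigma_g,\sigma_{ugv})\le K(|u|+|v|).
\end{equation}

\subsection{Combing paths of powers}

For $s\in G$ and $D\ge0$, let
$$
\Min_D(s):=\{z\in G\mid d(z,sz)\le D\}=\{z\in G\mid |z^{-1}sz|\le D\}.
$$
This set is invariant under left multiplication by powers of $s$. The first
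part of the next lemma is the observation behind the quasiconvexity of
centralizers in \cite{GS,Sh}. The second part is a weaker substitute which is
also valid in the asynchronous case.

\begin{lemma}\label{lem:powers}
Let $s\in G$ be nontrivial.
\begin{enumerate}
\item For any bicombing and any $n\ge1$, the path $\sigma_{s^n}$ lies in
$\Min_D(s)$, where $D=2|s|\,w((n+2)|s|)$.
\item For an admissible bicombing there is a constant $D$, depending on $s$
but not on $n$, such that for every $n\ge1$ each vertex of $\sigma_{s^n}$ is
within distance $n$ of $\Min_D(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:width} with $u=s$, $g=s^n$ and $v=s^{-1}$, and it
implies part (2) in the synchronous case. So suppose that condition (2) of
Definition~\ref{def:admissible} holds. Write $\sigma=\sigma_{s^n}$,
$\ell=\ell_{s^n}$ and $E=2K|s|$. By \eqref{eq:hausdorff} there is a map $\phi$
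from $\{0,\dots,\ell\}$ to itself with $d(s\sigma(i),\sigma(\phi(i)))\le E$
for all $i$. Since $s$ moves both endpoints of $\sigma$ a distance
$|s|\le E$, we may take $\phi(0)=0$ and $\phi(\ell)=\ell$.

Let $B=K(2E+1+K)$ and $B'=K(B+2E+K)$. The quasigeodesic inequality shows that
$|\phi(i+1)-\phi(i)|\le B$ for all $i<\ell$, and that $|\phi(i)-\phi(j)|\le B$
implies $|i-j|\le B'$. We claim that
\begin{equation}\label{eq:monotone}
j>i+B' \quad\Longrightarrow\quad \phi(j)>\phi(i).
\end{equation}
Indeed, if $\phi(j)\le\phi(i)$, then since $\phi(\ell)\ge\phi(i)$ there is a
$j'\ge j$ with $|\phi(j')-\phi(i)|\le B$. Hence $j-i\le j'-i\le B'$.

Now let $D'=\max\{B',EK(|s|+K)\}$. Given $i_0\in\{0,\dots,\ell\}$, define
$i_{k+1}=\phi(i_k)$. Suppose that $|i_{k+1}-i_k|>D'$ for all integers
$0\le k\le n/E$. By \eqref{eq:monotone} these differences all have the same
sign. There are more than $n/E$ of them, so $\ell>nK(|s|+K)$. This contradicts
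the inequality $\ell\le K(|s^n|+K)$.

Thus $|i_{k+1}-i_k|\le D'$ for some $k\le n/E$, and so $\sigma(i_k)$ lies in
$\Min_{D'+E}(s)$. By induction $d(s^k\sigma(i_0),\sigma(i_k))\le kE\le n$.
Therefore $\sigma(i_0)$ is within distance $n$ of the point
$s^{-k}\sigma(i_k)\in\Min_{D'+E}(s)$.
\end{proof}

\section{Lamp functions obstruct admissible bicombings}\label{sec:lamps}

Throughout this section $a$ and $t$ are elements of $G$ for which the
conjugates $a_j:=t^jat^{-j}$, $j\in\Z$, commute with one another. We need a
way to read off the brightness of the $j$th lamp at an arbitrary element of
$G$, and not only at elements of $\langle a,t\rangle$.

\begin{definition}\label{def:lamp}
For a function $Y:G\to\R$ and $j\in\Z$, write $Y_j(g):=Y(t^{-j}g)$. We call
$Y$ a {\em lamp function} for $(a,t)$ if it satisfies the following.
\begin{enumerate}
\item[(L1)] For all $g\in G$ we have $Y(ag)=Y(g)+1$, and $Y(a_jg)=Y(g)$ for
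$j\ne0$.
\item[(L2)] There is a constant $M\ge1$ such that for all $g,h\in G$ the sum
$\sum_{j}|Y_j(g)-Y_j(h)|$ has finitely many nonzero terms and is at most
$M\,d(g,h)$.
\item[(L3)] For each $u\in G$ there is an integer $R(u)\ge0$ with the
following property. If $z\in G$ and $zuz^{-1}=a^Lt^{\pm1}$ for some $L\ge1$,
then any two integers in the set $\{j\mid Y_j(zu)\ne Y_j(z)\}$ differ by at
most $R(u)$.
\end{enumerate}
Given these numbers, we set $\rho(D):=\max\{R(u)\mid |u|\le D\}$.
\end{definition}

Let $Y$ be a lamp function. With $\delta$ denoting the Kronecker symbol, (L1)
gives
\begin{equation}\label{eq:equivariance}
Y_j(tg)=Y_{j-1}(g) \qquad\text{and}\qquad Y_j(a_kg)=Y_j(g)+\delta_{jk}.
\end{equation}
By (L2) we have $Y_{j-1}(1)=Y_j(t)=Y_j(1)$ for all but finitely many $j$, and
so $\Theta:=\sup_j|Y_j(1)|$ is finite. Applying (L2) again, for each $g\in G$
we have
\begin{equation}\label{eq:tails}
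|Y_j(g)|\le\Theta \quad\text{whenever $|j|$ is sufficiently large.}
\end{equation}

\begin{notation}\label{not:profile}
Fix integers $L,n\ge1$.
\begin{itemize}
\item Let $s:=a^Lt$ and $r:=a^Lt^{-1}$.
\item The {\em profile} of $g\in G$ is the vector
$P(g)=(P_0(g),\dots,P_{n-1}(g))$, where $P_j(g)$ is the point of $[0,L]$
closest to $Y_j(g)$.
\item For $0\le m\le n$, let $f_m$ be the vector whose $j$th entry is $L$ for
$j<m$ and $0$ for $j\ge m$. Let $b_m$ be the vector whose $j$th entry is $0$
for $j<m$ and $L$ for $j\ge m$.
\end{itemize}
\end{notation}

We use the $\ell^1$ norm on $\R^n$, so that $\|P(g)-P(h)\|\le M\,d(g,h)$.
Since the $a_j$ commute and $r^n=a_0^La_{-1}^L\cdots a_{1-n}^Lt^{-n}$, we have
\begin{equation}\label{eq:reversal}
s^n=a_0^La_1^L\cdots a_{n-1}^L\,t^n=t^{n-1}\,r^n\,t^{n+1}.
\end{equation}

The next lemma says that at a point moved a bounded distance by $s$ the lit
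lamps form an initial segment of the row, while for $r$ they form a terminal
segment.

\begin{lemma}\label{lem:steps}
Let $D\ge0$.
\begin{enumerate}
\item If $z\in\Min_D(s)$, then $\|P(z)-f_m\|\le\Theta n+\rho(D)L$ for some
$m$.
\item If $z\in\Min_D(r)$, then $\|P(t^{n-1}z)-b_m\|\le\Theta n+\rho(D)L$ for
some $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho(D)$. For (1), apply (L3) with $u=z^{-1}sz$, so that $zu=sz$.
By \eqref{eq:equivariance} there is an integer $k$ such that
$$
Y_j(z)=Y_j(sz)=Y_{j-1}(z)+L\delta_{j0}
\qquad\text{for all } j\notin[k,k+\rho].
$$
If $0\le j<k$, we iterate this relation toward $-\infty$ and use
\eqref{eq:tails} to obtain $|Y_j(z)-L|\le\Theta$. If $j\ge\max\{0,k+\rho\}$,
we iterate toward $+\infty$ to obtain $|Y_j(z)|\le\Theta$. At most $\rho$ of
the indices $0,\dots,n-1$ remain, and each contributes at most $L$ to the
norm. The estimate follows, with $m$ the integer in $[0,n]$ closest to $k$.

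For (2), the same reasoning gives an integer $k$ such that
$$
Y_j(z)=Y_j(rz)=Y_{j+1}(z)+L\delta_{j0}
\qquad\text{for all } j\notin[k,k+\rho].
$$
Hence $|Y_j(z)-L|\le\Theta$ for $k+\rho<j\le0$, and $|Y_j(z)|\le\Theta$ for
$j\le\min\{0,k\}$. The entries of $P(t^{n-1}z)$ are the truncations of
$Y_{1-n}(z),\dots,Y_0(z)$, in that order, and again at most $\rho$ of them are
unaccounted for.
\end{proof}

\begin{lemma}\label{lem:apart}
Let $\sigma$ be any bicombing of $G$, and suppose that $L\ge32(\Theta+M)$ and
$n\ge32\rho(D)$. Suppose also that every vertex of $\sigma_{s^n}$ is within
distance $n$ of $\Min_D(s)$, and every vertex of $\sigma_{r^n}$ is within
distance $n$ of $\Min_D(r)$. Then
$$
d_H(\sigma_{s^n},\,t^{n-1}\sigma_{r^n})\ge\frac{nL}{4M}.
$$
\end{lemma}

\begin{proof}
The hypotheses give $Mn+\Theta n+\rho(D)L\le nL/16$. By Lemma~\ref{lem:steps},
the profile of each vertex of $\sigma_{s^n}$ is within $nL/16$ of some $f_m$,
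and the profile of each vertex of $t^{n-1}\sigma_{r^n}$ is within $nL/16$ of
some $b_m$.

We have $\|P(1)\|\le\Theta n<nL/2$. For $0\le j<n$, equations
\eqref{eq:equivariance} and \eqref{eq:reversal} give $Y_j(s^n)=L+Y_{j-n}(1)$,
so $\|P(s^n)\|\ge(L-\Theta)n>nL/2$. The norm of the profile changes by at most
$M\le nL/32$ at each step of $\sigma_{s^n}$. Hence this path has a vertex $z$
for which $\|P(z)\|$ is within $nL/32$ of $nL/2$. Choose $m$ with
$\|P(z)-f_m\|\le nL/16$. Since $\|f_m\|=mL$, we obtain
$\min\{m,n-m\}\ge13n/32$.

For any $m'$, the vectors $f_m$ and $b_{m'}$ differ by $L$ in each entry with
$j<\min\{m,m'\}$ or $j\ge\max\{m,m'\}$. There are at least $\min\{m,n-m\}$
such entries. Therefore every vertex $z'$ of $t^{n-1}\sigma_{r^n}$ satisfies
\[
M\,d(z,z')\ge\|P(z)-P(z')\|\ge\frac{13nL}{32}-\frac{2nL}{16}>\frac{nL}{4}.
\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:obstruction}
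If $G$ has a lamp function for some pair $(a,t)$, then $G$ has no admissible
bicombing.
\end{theorem}

\begin{proof}
The conditions of Definition~\ref{def:lamp} do not depend on the finite
generating set, apart from the value of $M$. Suppose that $\sigma$ is
admissible with constant $K$, and fix $L\ge32(\Theta+M)$ with $L>8MK|t|$. The
elements $s$ and $r$ are nontrivial. Indeed, otherwise $t$ would commute with
$a$, and $a_1=a$ is impossible by (L1). Lemma~\ref{lem:powers}(2) provides a
constant $D$ which serves for both $s$ and $r$ and for all $n$. Choose
$n>32\rho(D)$. Then Lemma~\ref{lem:apart}, together with \eqref{eq:hausdorff}
and \eqref{eq:reversal}, gives
$$
\frac{nL}{4M}\le d_H(\sigma_{s^n},t^{n-1}\sigma_{r^n})\le 2nK|t|,
$$
contrary to the choice of $L$.
\end{proof}

\section{Constructing lamp functions from cube complexes}\label{sec:cubes}

This section is devoted to the following result, in which the action is not
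required to be proper.

\begin{theorem}\label{thm:abelian}
Let $G$ be a group with an admissible bicombing, acting by cubical
automorphisms on a locally finite CAT(0) cube complex $X$. Let $A\le G$ be
abelian, and let $t\in G$ normalize $A$. Then for each $c\in A$ there is an
integer $q\ge1$ such that $c^{-1}t^qct^{-q}$ has bounded orbits in $X$.
\end{theorem}

\subsection{Half-spaces and transfer characters}

We regard half-spaces of $X$ as sets of vertices, and we fix a vertex $o$. Two
half-spaces {\em cross} if they and their complements have four nonempty
intersections. For vertices $x$ and $y$, let $\cH(x,y)$ be the set of
half-spaces containing $y$ and not $x$. We use two standard facts; see Sageev
\cite{Sag} and Niblo and Reeves \cite{NR}.
\begin{enumerate}
\item[(X1)] The cardinality of $\cH(x,y)$ is the distance $d_X(x,y)$ in the
1-skeleton.
\item[(X2)] If $x\ne y$, then there is a vertex $x'$, lying in a common cube
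with $x$, such that $\cH(x',y)$ is obtained from $\cH(x,y)$ by deleting the
elements which are maximal under inclusion.
\end{enumerate}
Here $x'$ is the next vertex on the normal cube path from $x$ to $y$. By (X2),
local finiteness and induction, for each $k$ there are only finitely many
vertices $y$ such that every chain in $\cH(o,y)$ has at most $k$ elements. By
(X1), a strictly decreasing infinite sequence of half-spaces has empty
intersection.

Let $g\in G$, and let $\hs$ be a half-space whose $\langle g\rangle$-orbit is
infinite. Let $\epsilon_i$ be $1$ if $o\in g^i\hs$ and $0$ otherwise. Then
$\epsilon_{i-1}\ne\epsilon_i$ exactly when $g^i\hs$ separates $o$ from $go$,
so $\epsilon_i$ has limits $\epsilon_{\pm\infty}$ as $i\to\pm\infty$. We call
$\hs$ {\em attracting} for $g$ if $\epsilon_{-\infty}=1$ and
$\epsilon_{+\infty}=0$. By (X1) this does not depend on $o$. Hence the
centralizer of $g$ preserves the set of attracting half-spaces for $g$.

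\begin{lemma}\label{lem:nested}
If $g$ has unbounded orbits in $X$, then there are an attracting half-space
$\hs$ for $g$ and an integer $k\ge1$ with $g^k\hs\subsetneq\hs$.
\end{lemma}

\begin{proof}
For $n\ge1$ the set $\cH(o,g^no)$ is contained in $\bigcup_i g^i\cH(o,go)$, so
it meets at most $d_X(o,go)$ orbits of $\langle g\rangle$. The vertices $g^no$
are distinct, so for some $n$ this set contains a chain with more than
$d_X(o,go)$ elements. Two of them lie in one orbit, and so
$g^k\hs\subsetneq\hs$ for some half-space $\hs$ and some $k\ne0$. If $k<0$,
replace $\hs$ by its complement and $k$ by $-k$. The half-spaces $g^{ki}\hs$
then decrease strictly with $i$. They therefore omit $o$ for large positive
$i$, and, as we see by passing to complements, contain $o$ for large negative
$i$. Thus $\hs$ is attracting.
\end{proof}

Next we recall the transfer character of a commensurated set, for which we
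refer to Cornulier \cite{Co}. For a set $\cO$ of half-spaces and an element
$g$ preserving $\cO$, define
$$
\chi_\cO(g):=\#(\cO\cap\cH(o,go))-\#(\cO\cap\cH(go,o))
=\sum_{\hs\in\cO}\big(\mathbf 1_{g^{-1}\hs}(o)-\mathbf 1_{\hs}(o)\big).
$$
The signed count $\#(\cO\cap\cH(x,y))-\#(\cO\cap\cH(y,x))$ is additive along
sequences of vertices and is invariant under the stabilizer of $\cO$. Hence
$\chi_\cO$ is a homomorphism from this stabilizer to $\Z$, independent of $o$,
and $\chi_{t\cO}(tgt^{-1})=\chi_\cO(g)$ for all $t\in G$. The second formula
shows that $\chi_\cO(g)$ depends only on the permutation of $\cO$ induced by
$g$. If $\cO$ is a single $\langle g\rangle$-orbit, the sum telescopes. It is
$0$ for a finite orbit and $\epsilon_{-\infty}-\epsilon_{+\infty}$ for an
infinite one.

\begin{definition}
Let $A\le G$ be abelian. A {\em direction} of $A$ is an $A$-orbit of
half-spaces. For $b\in A$, let $\chi(b)$ be the function
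$\cO\mapsto\chi_\cO(b)$ on the set of directions. Its support is finite by
(X1), and is denoted $\supp(b)$.
\end{definition}

\begin{lemma}\label{lem:kernel}
Let $A\le G$ be abelian and let $b\in A$. If a direction $\cO$ contains an
attracting half-space for $b$, then $\chi_\cO(b)$ is the number of
$\langle b\rangle$-orbits in $\cO$. Moreover, $\chi(b)=0$ if and only if $b$
has bounded orbits.
\end{lemma}

\begin{proof}
Since $A$ centralizes $b$, if one member of $\cO$ is attracting then all are.
Each $\langle b\rangle$-orbit in $\cO$ then contributes $1$ to $\chi_\cO(b)$.
With Lemma~\ref{lem:nested}, this shows that $\chi(b)\ne0$ when $b$ has
unbounded orbits. The converse follows from
$n|\chi_\cO(b)|=|\chi_\cO(b^n)|\le d_X(o,b^no)$.
\end{proof}

\subsection{A grid of half-spaces}

The normalizer of $A$ permutes the directions of $A$. Directions with infinite
orbits give rise to lamps, as follows.

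\begin{lemma}\label{lem:grid}
Let a finitely generated group $G$ act on $X$, let $A\le G$ be abelian, and
let $t$ normalize $A$. Suppose that $b\in A$ has $\chi(b)\ne0$, and that every
direction in $\supp(b)$ has an infinite $\langle t\rangle$-orbit. Then $G$ has
a lamp function for a pair consisting of a power of $b$ and a power of $t$.
\end{lemma}

\begin{proof}
Since $\supp(b)$ is finite, after replacing $t$ by a power we may assume that
the sets $t^j\supp(b)$, $j\in\Z$, are pairwise disjoint. By
Lemmas~\ref{lem:nested} and \ref{lem:kernel} there is an attracting half-space
$\hs$ for $b$ with $b^k\hs\subsetneq\hs$ for some $k\ge1$. Let $\cO=A\hs$ and
$m=\chi_\cO(b)\ge1$.

The group $A$ acts on $\cO$ through an abelian group acting simply
transitively, in which the image of $\langle b\rangle$ has index $m$. So for
each $j$ the element $t^jb^mt^{-j}$ acts on $\cO$ as some power $b^e$. If
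$j\ne0$, then
$$
em=\chi_\cO(t^jb^mt^{-j})=m\,\chi_{t^{-j}\cO}(b)=0,
$$
and so $e=0$. Thus $a:=b^{km}$ satisfies $a\hs\subsetneq\hs$, and $a_j$ fixes
every member of $\cO$ for $j\ne0$. The $a_j$ commute because they lie in $A$.

Define $\hs_{j,i}:=t^ja^i\hs$, and refer to $\{\hs_{j,i}\mid i\in\Z\}$ as {\em
column} $j$. Each column is a strictly decreasing chain. Different columns lie
in different directions, so all of these half-spaces are distinct. The element
$t$ carries column $j$ to column $j+1$. The element $a_j$ sends $\hs_{j,i}$ to
$\hs_{j,i+1}$, and fixes every member of every other column. Let
$$
Y(g):=\min\{i\in\Z\mid go\notin\hs_{0,i}\},
\qquad\text{so that}\qquad
Y_j(g)=\min\{i\in\Z\mid go\notin\hs_{j,i}\}.
$$
Condition (L1) is immediate. The number $|Y_j(g)-Y_j(h)|$ counts the members
of column $j$ which separate $go$ from $ho$. The sum of these numbers is at
most $2d_X(go,ho)$, which gives (L2).

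To verify (L3), we first note that two half-spaces of the grid cross if and
only if they lie in different columns. Those in the same column are nested or
equal. If $j\ne j'$, then $Y_j$ and $Y_{j'}$ take all pairs of integer values
on the subgroup $\langle a_j,a_{j'}\rangle$, and so $\hs_{j,i}$ crosses
$\hs_{j',i'}$ for all $i$ and $i'$.

Now suppose that $zuz^{-1}=a^Lt^\varepsilon$ with $\varepsilon=\pm1$, and that
$Y_j(zu)\ne Y_j(z)$ and $Y_{j'}(zu)\ne Y_{j'}(z)$. Then there are half-spaces
$\ks$ and $\ks'$, each separating $o$ from $uo$, such that $z\ks$ lies in
column $j$ and $z\ks'$ lies in column $j'$. For $e\in\Z$ the half-space
$zu^e\ks=(a^Lt^\varepsilon)^ez\ks$ lies in column $j+\varepsilon e$. It
follows that $e=\varepsilon(j'-j)$ is the unique integer for which $u^e\ks$
does not cross $\ks'$. Thus $|j'-j|$ is determined by $u$, $\ks$ and $\ks'$.
For a given $u$ there are only finitely many choices of $\ks$ and $\ks'$,
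which proves (L3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Choose $q\ge1$ so that $t^q$ fixes each direction in $\supp(c)$ whose
$\langle t\rangle$-orbit is finite, and let $b=c^{-1}t^qct^{-q}\in A$. Then
$$
\chi_\cO(b)=\chi_{t^{-q}\cO}(c)-\chi_\cO(c)
$$
for every direction $\cO$. Suppose that $\cO$ has a finite
$\langle t\rangle$-orbit. If either $\cO$ or $t^{-q}\cO$ lies in $\supp(c)$,
then these two directions are equal. Otherwise both terms on the right vanish.
In either case $\chi_\cO(b)=0$.

So every direction in $\supp(b)$ has an infinite orbit. By
Lemma~\ref{lem:grid} and Theorem~\ref{thm:obstruction} we must have
$\chi(b)=0$, and by Lemma~\ref{lem:kernel} the element $b$ has bounded orbits.
\end{proof}

\section{The solvable subgroup theorem}\label{sec:solvable}

An action on a locally finite complex is proper when its vertex stabilizers
are finite. In that case an element with bounded orbits has finite order. We
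can now state our main result.

\begin{theorem}\label{thm:solvable}
Let $G$ be a group with an admissible bicombing, for instance a semihyperbolic
or biautomatic group, which acts properly on a locally finite CAT(0) cube
complex. Then every finitely generated torsion-free solvable subgroup of $G$
is virtually abelian. In particular, $G$ does not contain $\Z\wr\Z$.
\end{theorem}

Theorem~\ref{thm:abelian} controls one element of the normalizer at a time. To
pass to the whole subgroup we use the following elementary fact, which is
presumably well known.

\begin{lemma}\label{lem:orbits}
Let a finitely generated solvable group $H$ act transitively on a set
$\Omega$. If every cyclic subgroup of $H$ has only finite orbits, then
$\Omega$ is finite.
\end{lemma}

\begin{proof}
We induct on the derived length $k$ of $H$, the case $k=0$ being trivial. Let
$B=H^{(k-1)}$. By the inductive hypothesis applied to $H/B$, there are
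finitely many $B$-orbits. Let $\Omega_1$ be one of them. Its stabilizer has
finite index in $H$, and so is finitely generated. Let $H_1$ and $B_1$ be the
images of this stabilizer and of $B$ in the symmetric group of $\Omega_1$.

The abelian group $B_1$ acts simply transitively, so it is a torsion group,
and $H_1=B_1\rtimes Q$, where $Q$ is a point stabilizer. The group
$Q\cong H_1/B_1$ is finitely generated, of derived length less than $k$. Its
action on $\Omega_1$ is equivalent to its conjugation action on $B_1$, and by
induction the orbits of this action are finite. Now $B_1$ is generated by the
$Q$-conjugates of the $B_1$-coordinates of a finite generating set of $H_1$.
So $B_1$ is a finitely generated abelian torsion group, and $\Omega_1$ is
finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
Let $H\le G$ be finitely generated, torsion-free and solvable. We induct on
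its derived length $k$, and may assume that $k\ge2$. Let $A=H^{(k-1)}$, and
let $\Omega$ be the union of the sets $\supp(c)$ for $c\in A$. The group $H$
acts on $\Omega$. Since $A$ is torsion-free and the action on $X$ is proper,
Lemma~\ref{lem:kernel} shows that $\chi$ is injective on $A$.

We claim that $\Omega$ is finite. Let $t\in H$ and $\cO\in\supp(c)$. By
Theorem~\ref{thm:abelian} some power $t^q$ with $q\ge1$ commutes with $c$, and
hence permutes the finite set $\supp(c)$. So every cyclic subgroup of $H$ has
finite orbits in $\Omega$, and by Lemma~\ref{lem:orbits} every $H$-orbit in
$\Omega$ is finite. Moreover, $\cO$ contains a half-space separating $o$ from
$co$. Writing $c$ as a word in a fixed finite symmetric generating set of $H$,
we see that this half-space is an $H$-translate of one separating $o$ from
$xo$ for some generator $x$. There are finitely many of the latter, so there
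are finitely many $H$-orbits in $\Omega$. This proves the claim.

Let $H_0$ be the kernel of the action on $\Omega$, a subgroup of finite index
in $H$. For each $\cO\in\Omega$ the homomorphism $\chi_\cO$ is defined on all
of $H_0$, and so vanishes on $[H_0,H_0]$. Since $\chi$ is injective on $A$, we
have $A\cap[H_0,H_0]=1$. This intersection contains $H_0^{(k-1)}$, because
$k\ge2$. Thus $H_0$ has derived length less than $k$, and it is virtually
abelian by the inductive hypothesis.
\end{proof}

By \cite{Fa1,Fa2}, the hypothesis on the action holds for subgroups of $V$ and
for subgroups of diagram groups over finite semigroup presentations. Since
Theorem~\ref{thm:abelian} does not require properness, it also applies to
groups which merely map to these.

\begin{corollary}\label{cor:maps}
Let $G$ be a finitely generated group with a homomorphism to $V$, or to a
diagram group over a finite semigroup presentation, which is injective on some
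subgroup isomorphic to $\Z\wr\Z$. Then $G$ has no admissible bicombing.
\end{corollary}

\begin{proof}
Let $A$ be the base group of $\Z\wr\Z$, let $t$ be the shift, and let
$1\ne c\in A$. For every $q\ge1$ the image of $c^{-1}t^qct^{-q}$ has infinite
order, and so has unbounded orbits in Farley's complex. Now apply
Theorem~\ref{thm:abelian}.
\end{proof}

For example, this covers the braided Thompson group $BV$ of Brin \cite{Br} and
Dehornoy \cite{De}, whose projection to $V$ is injective on the copy of $F$
formed by the unbraided diagrams.

\section{Groups of piecewise smooth homeomorphisms}\label{sec:pl}

An orientation-preserving homeomorphism of the circle $\R/\Z$ is {\em
piecewise $C^1$} if the circle is a finite union of closed arcs on each of
which it is $C^1$ with positive derivative. It is {\em piecewise linear} if it
can be taken to be affine on each arc. We place no restriction on slopes or
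breakpoints, and we regard increasing homeomorphisms of $[0,1]$ as
homeomorphisms of the circle fixing $0$.

\begin{theorem}\label{thm:pl}
Let $G$ be a group of piecewise $C^1$ homeomorphisms of the circle which has
an admissible bicombing. Then any two piecewise linear elements of $G$ with a
common fixed point commute. In particular, a finitely generated group of
increasing piecewise linear homeomorphisms of $[0,1]$ has an admissible
bicombing if and only if it is abelian.
\end{theorem}

In this setting the role of the half-spaces is played by the jump
$J(g,x):=\log g'_+(x)-\log g'_-(x)$ of the one-sided derivatives. For each $g$
it is nonzero at only finitely many points $x$, the {\em breakpoints} of $g$.
The chain rule gives
$$
J(gh,x)=J(g,hx)+J(h,x).
$$

\begin{lemma}\label{lem:jump}
Let $G$ be a finitely generated group of piecewise $C^1$ homeomorphisms of the
circle, and let $a,t\in G$ be such that the conjugates $a_j$ commute. Suppose
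that $a$ fixes a point $p$, that $J(a,p)\ne0$, and that $a$ is the identity
near $t^jp$ for every $j\ne0$. Then
$$
Y(g):=J(g^{-1},p)/J(a^{-1},p)
$$
is a lamp function for $(a,t)$. For $R(u)$ one may take any nonnegative
integer which bounds $|e|$ whenever $x$ and $u^ex$ are breakpoints of $u^{-1}$
lying on an infinite orbit of $u$.
\end{lemma}

\begin{proof}
Let $\alpha=J(a^{-1},p)=-J(a,p)$ and $p_j=t^jp$. The points $p_j$ are
distinct, because $a$ is not the identity near $p$. For $j\ne0$ the map $a_j$
is the identity near $p$, so (L1) follows from the chain rule. Since
$Y_j(g)=J(g^{-1}t^j,p)/\alpha$, the chain rule also gives
\begin{equation}\label{eq:jump}
Y_j(gu)-Y_j(g)=J(u^{-1},g^{-1}p_j)/\alpha
\qquad\text{for all } g,u\in G.
\end{equation}
The points $g^{-1}p_j$ are distinct. So only finitely many of these
differences are nonzero, and their absolute values sum to at most
$\sum_x|J(u^{-1},x)|/|\alpha|$. Letting $u$ range over the generators gives
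(L2).

Finally, suppose that $zuz^{-1}=a^Lt^\varepsilon$ with $\varepsilon=\pm1$.
This element sends $p_j$ to $p_{j+\varepsilon}$, so the points $z^{-1}p_j$
form an infinite orbit of $u$. By \eqref{eq:jump}, we have $Y_j(zu)\ne Y_j(z)$
exactly when $z^{-1}p_j$ is a breakpoint of $u^{-1}$. This gives (L3) with the
stated value of $R(u)$. Such a value exists because $u^{-1}$ has finitely many
breakpoints, and two points of an infinite orbit determine the exponent $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pl}]
Suppose that $f,g\in G$ are piecewise linear, have a common fixed point, and
do not commute. We find commuting conjugates by the argument of Brin and
Squier \cite{BS}, which Guba and Sapir \cite{GuS} also used to produce copies
of $\Z\wr\Z$.

Let $H=\langle f,g\rangle$. The points moved by $H$ form a finite union of
disjoint open arcs, which we call orbitals. The one-sided slope at an endpoint
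of an orbital is a homomorphism on $H$, so on each orbital every element of
$[H,H]$ is the identity near both ends. Choose $1\ne a\in[H,H]$ acting
nontrivially on as few orbitals as possible. Let $I$ be one of these, and let
$[p,p']\subset I$ be the smallest closed interval containing the points of $I$
moved by $a$. Since $H$ fixes no point of $I$, there is a $t\in H$ with
$tp>p'$. The intervals $t^j[p,p']$ are then pairwise disjoint.

The commutator $[a_i,a_j]$ is trivial on $I$, and also on every orbital on
which $a$ is trivial. By the choice of $a$, it is the identity. The map $a$ is
the identity just to the left of $p$, and it is affine and not the identity
just to the right, so $J(a,p)\ne0$. It is also the identity near $t^jp$ for
$j\ne0$. By Lemma~\ref{lem:jump} the group $G$ has a lamp function,
contradicting Theorem~\ref{thm:obstruction}.

For the last statement it remains only to recall that finitely generated
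abelian groups are semihyperbolic \cite{AB}.
\end{proof}

\section{The width of a bicombing of $F$}\label{sec:width}

Thompson's group $F$ consists of the increasing piecewise linear
homeomorphisms of $[0,1]$ with dyadic breakpoints and with slopes that are
powers of $2$; see \cite{CFP}. For this group the function $\rho$ is at most
linear, which turns the argument of Section~\ref{sec:lamps} into an estimate.

\begin{theorem}\label{thm:width}
For each finite generating set of $F$ there is a constant $c>0$ such that
every bicombing of $F$, whatever the lengths of its paths, has width
$w(N)\ge cN^{1/3}$ for all $N\ge1$.
\end{theorem}

Fix $t\in F$ with $t(x)>x$ for all $0<x<1$, let $p=1/2$, and fix $a\in F$
whose set of moved points is an interval $(p,p')$ with $p'<tp$. The hypotheses
of Lemma~\ref{lem:jump} hold, and we use the lamp function which it provides.

\begin{lemma}\label{lem:linear}
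The numbers $R(u)$ can be chosen so that $\rho(D)\le CD$ for all $D\ge1$,
where $C$ depends only on the generating set.
\end{lemma}

\begin{proof}
If $u$ is not conjugate to any $a^Lt^{\pm1}$, we may take $R(u)=0$. Otherwise
$u$ has no fixed point in $(0,1)$, because $a^Lt^{\pm1}$ carries each interval
$[t^jp,t^{j+1}p)$ onto an adjacent one.

A standard dyadic interval is one of the form $[i/2^e,(i+1)/2^e]$; any two of
these are nested or have disjoint interiors. The reduced tree pair diagram for
$u^{-1}$ gives a partition $0=y_0<y_1<\dots<y_k=1$ into standard dyadic
intervals, each of which $u^{-1}$ maps affinely onto a standard dyadic
interval. Each tree in this diagram has $k-1$ carets. By
\cite[Lemma~3.3]{CHST}, the number of carets exceeds the word length in the
standard generators by at most $2$. As $u\ne1$, it follows that $k\le C|u|$
for a constant $C$ depending only on our generating set.

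Let $I=[y_i,y_{i+1}]$ with $1\le i\le k-2$. If $I$ and $u^{-1}I$ were nested,
then $u$ would have a fixed point in $I\subset(0,1)$. So they have disjoint
interiors. Since the orbits of $u$ are monotone, each orbit meets
$[y_i,y_{i+1})$ at most once. Hence an orbit meets $[y_1,y_{k-1}]$ in at most
$k-1$ points, and these are consecutive. All breakpoints of $u^{-1}$ in
$(0,1)$ lie in this interval, so by Lemma~\ref{lem:jump} we may take $R(u)=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Fix a bicombing and $N\ge1$, and write $w=w(N)$ and $\lambda=|a|+|t|$. Taking
$i=0$ and $x\ne1$ in the definition of width shows that $w\ge1$. Let $L$ be
the least integer with $L\ge32(\Theta+M)$ and $L>8M|t|w$, and set
$$
D=2\lambda Lw \qquad\text{and}\qquad n=32\rho(D)+1.
$$
By Lemma~\ref{lem:linear}, we have $L\le C_1w$ and $n\le C_2w^2$ for constants
$C_1$ and $C_2$ which depend on neither $N$ nor the bicombing.

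Suppose that $N\ge3\lambda nL$. The elements $s$ and $r$ of
Notation~\ref{not:profile} have length at most $\lambda L$, and
$(n+2)\lambda L\le N$. So by Lemma~\ref{lem:powers}(1) the paths
$\sigma_{s^n}$ and $\sigma_{r^n}$ lie in $\Min_D(s)$ and $\Min_D(r)$,
respectively. We also have $|t^{n-1}|+|r^n|+|t^{n+1}|\le N$. Then
Lemma~\ref{lem:apart}, together with \eqref{eq:width} and
\eqref{eq:reversal}, gives
$$
\frac{nL}{4M}\le d_H(\sigma_{s^n},t^{n-1}\sigma_{r^n})\le2n|t|w,
$$
contrary to the choice of $L$. Therefore
$N<3\lambda nL\le3\lambda C_1C_2\,w^3$, which is the required bound.
\end{proof}

\end{document}
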